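\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Zp}{\mathbb Z_{(p)}}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\newcommand{\so}{\mathfrak s_0}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{The integral Heegaard Floer homology of a surface times a circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the graded $\Z[U]$-module $HF^+(\Sigma_g\times S^1,\so;\Z)$ for every genus, where $c_1(\so)=0$. Its torsion subgroup splits off as a sum of towers, whose orders and lowest degrees are read from lattice walks. The action of $U$ on the reduced part is governed by Bernoulli numbers. We decompose this part over $\Q$, and show that modulo $p$ it detects irregular primes. We also prove that the description of $HF^\infty(\Sigma_g\times S^1)$ by cup products does not extend to all 3-manifolds: for each prime $p$ there is a manifold with $b_1=8p$ whose $HF^\infty$ over $\Fp$ is smaller than its cup homology. These examples disprove a conjecture of Ozsv\'ath and Szab\'o.
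\end{abstract}

\maketitle

\section{Introduction}

\subsection{Preliminaries and motivation}
Let $\Sigma_g$ be a closed oriented surface of genus $g\ge1$. The Floer homology of $\Sigma_g\times S^1$ receives the relative invariants that arise in fiber sums of 4-manifolds, and it is a basic test of how cup products affect Heegaard Floer theory. Ozsv\'ath and Szab\'o \cite{OSknot} computed it in the non-torsion spin$^c$ structures.

In the torsion spin$^c$ structure $\so$, Jabuka and Mark \cite[Theorem 1.1]{JM} computed $HF^+$ with complex coefficients, except for the action of $U$ on the reduced part. They also found 2-torsion in the integral groups for $g\geq3$. Faulkner Valiente and Miller Eismeier \cite{FM} later computed $HF^\infty$ over $\Z$, by relating it to the cohomology of Heisenberg groups found by Lee and Packer \cite{LP}. This determines $HF^+$ in large degrees. (For torsion in the other Floer groups see \cite{CLW}.)

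These works leave open the integral torsion of $HF^+$ in low degrees, and the module structure of the reduced part even over $\mathbb C$. We settle both questions, and then ask how far the resulting picture extends to other manifolds. Throughout we use the standard orientation system of \cite[Theorem 10.12]{OS2}.

\subsection{Statement of results}
Write $\T_d$ for $\Z[U,U^{-1}]/U\Z[U]$, graded so that its lowest degree is $d$. Put
\[
\pi_n=\binom{2g}{g-n}-\binom{2g}{g-n-2},\qquad \nu_r=2^{g-r}\binom gr .
\]

A \emph{walk} of length $r$ is a sequence $\gamma=(h_0,\dots,h_r)$ of positive integers, called heights, with $h_0=1$ and $h_i-h_{i-1}=\pm1$. Let $\W_r$ be the set of these, and put $n(\gamma)=h_r-1$. For $1\le j\le n(\gamma)$, let $j+w_j(\gamma)$ be the greatest height that $\gamma$ reaches after its last visit to $j$. For a prime $p$ define
\[
q_p(\gamma,j)=\text{the largest power of $p$ that divides $j$ and is at most $w_j(\gamma)$.}
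\]

Let $M_r\subset\Z[t_1,\dots,t_r]$ be the group of polynomials of degree at most one in each variable. Let $\F^m\subset M_r$ be spanned by the monomials of degree at least $m$. Set
\[
\Delta f=f(t_1+1,\dots,t_r+1)-f(t_1,\dots,t_r),\qquad \G^m=\Delta^{-1}(\F^m).
\]
Let $R(r)$ be the graded $\Z[U]$-module that has the group
\begin{equation}\label{Rdef}
R(r)_m=(\G^m+\F^m)/(\ker\Delta+\F^m)
\end{equation}
in degree $2m-r-\frac32$, where $U:R(r)_m\to R(r)_{m-1}$ is induced by the identity of $M_r$.

\begin{theorem}\label{main}
For every $g\ge1$ there is an isomorphism of graded $\Z[U]$-modules
\begin{align*}
HF^+(\Sigma_g\times S^1,\so;\Z)\cong{}& HF^+_{red}\ \oplus\ \bigoplus_{n=0}^g\big(\T_{1/2-n}\oplus\T_{n-1/2}\big)^{\pi_n}\\
&\oplus\bigoplus_{r=0}^g\bigoplus_{\gamma\in\W_r}\bigoplus_{p}\bigoplus_{j=1}^{n(\gamma)}
\Big(\T_{n(\gamma)-2j/p-1/2}\otimes\Z/q_p(\gamma,j)\Big)^{\nu_r},
\end{align*}
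where $p$ runs over the primes and terms with $q_p(\gamma,j)=1$ are omitted. The reduced part is free abelian, and is isomorphic to $\bigoplus_rR(r)^{\nu_r}$ as a graded $\Z[U]$-module.
\end{theorem}

The first line is the integral form of \cite[Theorem 1.1]{JM}, and the second line is the torsion subgroup. This subgroup is $\T_{1/2}\otimes\Z/2$ for $g=3$, and $(\T_{-1/2}\oplus\T_{1/2}^{\,8}\oplus\T_{3/2})\otimes\Z/2$ for $g=4$. For $g=5$ it consists of 66 towers of order 2 together with $\T_{5/2}\otimes\Z/3$. The numbers $1,10,66$ agree with the value $2^{2g-1}+2^{g-1}-\binom{2g+1}g$ required by the mod 2 calculation of \cite{JM}.

It is shown in \cite{FM} that elements of prime power order $q$ occur in $HF^\infty$ exactly when $g\ge2q-1$. We can now say where they begin in $HF^+$.

\begin{corollary}\label{lowest}
Let $q>1$ be a power of the prime $p$, and let $g\ge2q-1$. The lowest degree in which $HF^+(\Sigma_g\times S^1,\so;\Z)$ has an element of order $q$ is
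\[
\max\{q,\,4q-2-g\}-2q/p-\tfrac12 .
\]
\end{corollary}

Next we consider the reduced part. Let $\mathcal C(l,d)$ be $\Q[U]/(U^l)$, graded with lowest degree $d$, and let $B_l$ be the Bernoulli numbers.

\begin{theorem}\label{red}
\textup{(a)} As a graded $\Q[U]$-module, $HF^+_{red}(\Sigma_g\times S^1,\so;\Q)\cong\bigoplus_{n=3}^gR_n^{\pi_n}$, where
\[
R_n=\begin{cases}
\bigoplus_{l=n-2,\,n-4,\dots}\mathcal C(l,\frac12-l)&n\text{ odd},\\[1ex]
\bigoplus_{l=n-3,\,n-7,\dots}\big(\mathcal C(l,-\frac12-l)\oplus\mathcal C(l,\frac32-l)\big)&n\text{ even},
\end{cases}
\]
and the sums are over positive $l$.

\textup{(b)} Let $g\ge3$ be odd and let $p>g$ be prime. Then $U^{g-3}$ annihilates $HF^+_{red}(\Sigma_g\times S^1,\so;\Fp)$ if and only if $p$ divides the numerator of $B_{g-1}$. Thus $p$ is irregular exactly when this happens for some odd $g$ with $3\le g<p$.
\end{theorem}

For example, when $g=13$ the operator $U^{10}$ is nonzero on the reduced part over $\Q$ but zero over $\mathbb F_{691}$. So the integral reduced part is not in general a sum of modules $\Z[U]/(U^l)$. Proposition \ref{bern} describes it over $\Z[1/g!]$ by matrices of Bernoulli numbers. At primes $p\le g$ we give no normal form for it beyond \eqref{Rdef}, and we do not determine the action of $H_1$.

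\subsection{Comparison to cup homology}
Let $Y$ be a closed oriented 3-manifold with a torsion spin$^c$ structure, and let $\mu_Y$ be its triple cup product form. There is a universal coefficient spectral sequence from $\Lambda^*H^1(Y)\otimes\Z[U,U^{-1}]$ to $HF^\infty(Y)$. Ozsv\'ath and Szab\'o conjectured that $d_3$ is contraction with $\mu_Y$ and that all later differentials vanish \cite[Conjecture 4.10]{OSplumb}. The homology of this contraction is Mark's cup homology $HC^\infty(Y)$ \cite{Mark}. A related conjecture \cite[Conjecture 2]{FM} asserts that $HF^\infty(Y;\Z)\cong HC^\infty(Y;\Z)$.

Over $\Q$ the two groups agree by \cite{KM,KLT}, and both conjectures hold for $\Sigma_g\times S^1$ by \cite{FM}. Lin and Miller Eismeier \cite{LM} gave an integral formula for the monopole counterpart of $HF^\infty$ which involves higher terms. As reported in \cite{FM}, extensive computer searches with this formula found no discrepancy. Nevertheless, both conjectures are false.

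\begin{theorem}\label{counter}
For every prime $p$ there is a closed oriented 3-manifold $Y$ with $H_1(Y)\cong\Z^{8p}$ such that, in the torsion spin$^c$ structure,
\[
\operatorname{rank}_{\Fp[U,U^{-1}]}HF^\infty(Y;\Fp)<\operatorname{rank}_{\Fp[U,U^{-1}]}HC^\infty(Y;\Fp).
\]
In particular $HF^\infty(Y;\Z)\not\cong HC^\infty(Y;\Z)$. The conjecture of Ozsv\'ath and Szab\'o fails for $Y$ with integer coefficients as well.
\end{theorem}

The proof uses the exponential that appears in the calculation of \cite{JM}. This exponential was already used in \cite{FM} to rule out a \emph{natural} isomorphism with cup homology.

For $p=2$, Theorem \ref{counter} contradicts Theorem 1.1 of Lidman's preprint \cite{Li}, which asserts an isomorphism over $\mathbb F_2$ for all $Y$. We have not identified the step in \cite{Li} at which the discrepancy arises. Our proof is the same for all primes, and any odd prime disproves both conjectures without conflict with \cite{Li}.

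\subsection{Organization}
Section \ref{surgery} restates the surgery calculation of \cite{JM} in terms of $\Delta$. Section \ref{tech} finds the polynomials that are translation invariant modulo a prime power, together with their orders of vanishing. Theorems \ref{main} and \ref{red} are proved in section \ref{floer}, and Theorem \ref{counter} in section \ref{other}.

\section{Knot Floer homology and surgery}\label{surgery}

The manifold $\Sigma_g\times S^1$ is 0-surgery on the Borromean knot in $\#^{2g}S^1\times S^2$. The knot Floer homology of this knot is
\[
C=\Lambda^*H^1(\Sigma_g)\otimes\Z[U,U^{-1}],
\]
with $\Lambda^l\otimes U^{-i}$ in degree $2i+l-g$. Let $N=\Lambda^*H^1(\Sigma_g)\otimes U\Z[U]$. Choose a symplectic basis $e_1,\dots,e_{2g}$ of $H^1(\Sigma_g)$, and put $z_i=e_{2i-1}e_{2i}$ and $\omega=\sum z_i$.

Let $x_I$ denote a product of one of $e_{2i-1},e_{2i}$ for each $i\in I$, and let $z_S=\prod_{i\in S}z_i$. The forms $x_Iz_S$ with $I\cap S=\emptyset$ are a basis of $\Lambda^*H^1(\Sigma_g)$. Contraction with $-\omega$ is the operator
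\[
L(x_Iz_S)=\sum_{i\in S}x_Iz_{S\setminus i}.
\]

We use the following result of \cite{JM} (Propositions 2.3 and 3.6, Lemma 3.7 and \S4.3), which is established there over $\Z$. Let $\psi$ be multiplication by $\exp(-U\omega)$, and let $J$ be the automorphism of $C$ determined by
\begin{equation}\label{flip}
\psi^{-1}J\psi=-\exp(U^{-1}L).
\end{equation}
Let $F^+:C/N\to C/(N+JN)$ be induced by $1+J$. Then there are $U$-equivariant exact sequences
\begin{equation}\label{ses}
0\to(\coker F^+)_{d+1}\to HF^+_{d+1/2}(\Sigma_g\times S^1,\so)\to(\ker F^+)_d\to0 .
\end{equation}
The source and target of $F^+$ are free abelian, so the same holds with other coefficients.

For polynomials in any set of variables, let $\tau$ be the operator that adds 1 to every variable, and let $D$ be the sum of the partial derivatives. Thus $\Delta=\tau-1$ and $\tau=\exp D$.

\begin{proposition}\label{model}
There is an exact sequence of graded $\Z[U]$-modules
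\[
0\to\bigoplus_{r=0}^gQ(r)^{\nu_r}\to HF^+(\Sigma_g\times S^1,\so)\to\bigoplus_{r=0}^gK(r)^{\nu_r}\to0,
\]
where
\begin{align*}
K(r)_m&=(\G^m+\F^m)/\F^m&&\text{lies in degree }2m-r-\tfrac32,\\
Q(r)_m&=M_r/(\F^m+\Delta M_r)&&\text{lies in degree }2m-r-\tfrac52,
\end{align*}
and $U$ is induced by the identity of $M_r$. Moreover $HF^+_{red}\cong\bigoplus_rR(r)^{\nu_r}$. The same statements hold over any coefficient ring, if the modules are formed from the polynomials over that ring.
\end{proposition}

\begin{proof}
Since $\psi N=N$, conjugation by $\psi$ allows us to replace $J$ by the right side of \eqref{flip}. The map $F^+$ then splits according to the factor $x_I$. There are $\nu_r$ such factors with $|I|=g-r$. Fix one, and number the remaining indices $1,\dots,r$.

In degree $2m-2-r$, identify $x_Iz_SU^{|S|-m+1}$ with $\prod_{i\in S}t_i\in M_r$. Then $N$ becomes $\F^m$, the operator $U^{-1}L$ becomes $D$, and $U$ becomes the identity map from level $m$ to level $m-1$. So $F^+$ becomes
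\[
-\Delta:M_r/\F^m\longrightarrow M_r/(\F^m+\tau\F^m).
\]
As $\F^m+\tau\F^m=\F^m+\Delta\F^m$, its kernel and cokernel are $K(r)_m$ and $Q(r)_m$. The degrees come from \eqref{ses}.

Finally, $U$ is onto on $Q(r)$, and $\G^m=\ker\Delta$ for $m>r$. Hence the image of a high power of $U$ in $K(r)_m$ is $(\ker\Delta+\F^m)/\F^m$, which gives the reduced part.
\end{proof}

\section{Preliminary technicalities}\label{tech}

Fix $r$ and a prime $p$, and write $M=M_r\otimes\Zp$. The letter $q$ denotes a power of $p$ greater than 1. Let $S_q$ be the set of pairs $(\gamma,j)$ with $\gamma\in\W_r$, where either $j=0$, or $1\le j\le n(\gamma)$ and $q\le q_p(\gamma,j)$. We first bound the number of solutions of $\Delta f\equiv0\pmod q$ in terms of $S_q$, and then construct that many solutions.

The corresponding question for $D$ in place of $\Delta$, without the filtration $\F^m$, is answered by Wilson's diagonal form for inclusion matrices \cite{Wi}; compare \cite{LP,FM}. Our argument is modeled on the role of Steinberg modules in the theory of tilting modules for $SL_2$ \cite{Do}, but needs none of that theory.

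\subsection{Digression on walks}
Let $V_h$ be the group of integer polynomials in $t$ of degree less than $h$, with $V_0=0$. If $t'$ is one of the variables of $M_l$, there is a $\tau$-equivariant exact sequence of free abelian groups
\begin{equation}\label{CG}
0\to V_{h-1}\otimes M_{l-1}\xrightarrow{\ t'-t\ }V_h\otimes M_l\xrightarrow{\ t'\mapsto t\ }V_{h+1}\otimes M_{l-1}\to0 .
\end{equation}
Applying it repeatedly to $M_r=V_1\otimes M_r$ gives a filtration with one quotient $V_{h_r}$ for each walk. In particular $\sum_{\gamma\in\W_r}h_r=2^r$.

\begin{lemma}\label{upper}
The image $Z_q$ of $\{f\in M:\Delta f\in qM\}$ in $M/pM$ has dimension at most $|S_q|$.
\end{lemma}

\begin{proof}
Let $\W'$ be the set of walks that never reach height $q$. We first show that
\begin{equation}\label{count}
|S_q|=|\W'|+\frac1q\Big(2^r-\sum_{\gamma\in\W'}h_r\Big).
\end{equation}
A walk in $\W'$ occurs in $S_q$ only with $j=0$. For any other walk, let $aq$ be the multiple of $q$ that it visits last. It then occurs exactly with $j=0,q,\dots,(a-1)q$. Reflecting the part of the walk after this last visit is an involution that preserves $a$ and exchanges the final heights $aq\pm b$. So the sum of $a$ over these walks equals the sum of $h_r/q$, which proves \eqref{count}.

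The operators $D^{(i)}=D^i/i!$ preserve integer polynomials. So do the operators $\Delta^{(i)}=\Delta^i/i!$, because $\Delta^{(i)}$ is $D^{(i)}$ plus an integer combination of the $D^{(l)}$ with $l>i$; the coefficients are Stirling numbers. If $\Delta f=qf'$ and $0<i<q$, then
\[
\Delta^{(i)}f=(q/i)\,\Delta^{(i-1)}f'\equiv0\pmod p .
\]
It is therefore enough to bound the dimension of the common kernel of $\Delta^{(1)},\dots,\Delta^{(q-1)}$ modulo $p$. This dimension is subadditive in the sequences \eqref{CG}.

On $V_h\otimes M_l$ with $h\le q$ it is at most $2^l$, because setting $t=0$ is injective on the common kernel. To see this, suppose $f\ne0$ is in the common kernel and vanishes at $t=0$. Its homogeneous part $f^*$ of top degree is killed by $D^{(i)}$ for $0<i<q$. Let $t^if_i$ be the term of $f^*$ with the least power of $t$. Then $0<i<q$ and $(D^{(i)}f^*)|_{t=0}=f_i\ne0$, a contradiction.

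Now apply \eqref{CG} repeatedly to $M_r$, stopping whenever $l=0$ or $h=q$. We obtain one quotient $V_{h_r}$ for each $\gamma\in\W'$, and it contributes at most 1. Every other quotient has the form $V_q\otimes M_l$, and contributes at most its rank divided by $q$. The total is at most the right side of \eqref{count}.
\end{proof}

\subsection{Calculations}
Let $c$ be a further indeterminate, which we treat as a scalar.

\begin{lemma}\label{Phi}
Let $j$ be a positive multiple of $q$. There is a linear map $\Phi:V_q\otimes\Zp\to M_{j+q-1}\otimes\Zp$ such that:
\begin{enumerate}
\item $\Phi\tau\equiv\tau\Phi\pmod q$;
\item $\Phi(t^l)$ has no terms of degree less than $l+j/p$;
\item $\Phi((t-c)^l)$ lies in the $l$-th power of the ideal generated by the $t_i-c$;
\item $\Phi(1)(c,\dots,c)=(c^p-c)^{j/p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polarization of a polynomial in $t$ of degree at most $n$ is the unique symmetric multilinear polynomial in $n$ variables that restricts to it on the diagonal. It commutes with translations, and sends $(t-c)^l$ to the $l$-th elementary symmetric function of the $t_i-c$ divided by $\binom nl$. For $n=q-1$ and $n=2q-1$ all these binomial coefficients are prime to $p$, by Lucas's theorem. In these two cases polarization is therefore defined over $\Zp$.

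Let $\sigma=(t^p-t)^{q/p}$. Since $\tau(t^p-t)\equiv t^p-t\pmod p$, we have $\tau\sigma\equiv\sigma\pmod q$. Consider the following operation on polynomials that have degree less than $q$ in $t$ and may involve other variables: multiply by $\sigma$, polarize $t$ into $2q-1$ new variables, and set $q-1$ of these equal to $t$. The result again has degree less than $q$ in $t$, and it involves $q$ more variables.

This operation commutes with $\tau$ modulo $q$, and raises the order of vanishing at the origin by at least $q/p$. It does not lower the order of vanishing at $(c,\dots,c)$, and it multiplies the value there by $\sigma(c)$. Define $\Phi$ by performing it $j/q$ times and then polarizing $t$ into $q-1$ variables.
\end{proof}

Number the steps of a walk $\gamma$ by $1,\dots,r$. Let $E=E(\gamma)$ be the set of down steps and $k=k(\gamma)=|E|$, so that $n(\gamma)=r-2k$. The \emph{partner} $l'$ of $l\in E$ is the last earlier step that goes from height $h_l$ to $h_l+1$. Distinct down steps have distinct partners. The polynomials
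\[
f_{\gamma,0}=\prod_{l\in E}(t_l-t_{l'})\in M_r
\]
are homogeneous of degree $k$ and are killed by $\Delta$. They are the standard polytabloids for partitions with two rows.

Now suppose that $j>0$ and $q=q_p(\gamma,j)>1$. Let $i$ be the first time after the last visit to $j$ at which $h_i=j+q$. Let $B$ be the set of up steps in $\{1,\dots,i\}$ that are not partners of down steps in $\{1,\dots,i\}$. It contains one step from $h$ to $h+1$ for each $1\le h<j+q$, so $|B|=j+q-1$.

Let $A$ be the set of down steps whose partners lie in $B$. Every element of $A$ is greater than $i$. Since the walk stays above height $j$ after time $i$, we have $|A|\le q-1$. Use the variables indexed by $B$ for the target of $\Phi$, and define
\[
f_{\gamma,j}=\Phi\Big(\prod_{l\in A}(t_l-t)\Big)\cdot\prod_{l\in E\setminus A}(t_l-t_{l'})\in M .
\]
Put $o(\gamma,j)=k(\gamma)+j/p$, also when $j=0$. By Lemma \ref{Phi}(1) and (2),
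\begin{equation}\label{props}
\Delta f_{\gamma,j}\in q_p(\gamma,j)M,\qquad f_{\gamma,j}\in\F^{o(\gamma,j)}\otimes\Zp .
\end{equation}

\begin{lemma}\label{indep}
For $(\gamma,j)\in S_p$, let $\bar f_{\gamma,j}$ be the homogeneous part of $f_{\gamma,j}$ of degree $o(\gamma,j)$, reduced modulo $p$. The $\bar f_{\gamma,j}$ are linearly independent.
\end{lemma}

\begin{proof}
Substitute $t_l=c+y_l$, and regard the result as a polynomial in the $y_l$. Its \emph{leading monomial} is the lexicographically greatest of the monomials of least degree, where $y_r>\dots>y_1$. Write $y_S=\prod_{l\in S}y_l$.

The leading monomial of $t_l-t_{l'}$ is $y_l$. For $j>0$ we also have
\[
\Phi\Big(\prod_{l\in A}(t_l-t)\Big)=\sum_{A'\subset A}(-1)^{|A'|}\,y_{A\setminus A'}\,\Phi\big((t-c)^{|A'|}\big).
\]
By Lemma \ref{Phi}(3), every monomial here has degree at least $|A|$. Those of degree $|A|$ with $A'\neq\emptyset$ are smaller than $y_A$, because all elements of $B$ precede all elements of $A$. By Lemma \ref{Phi}(4), the leading term of $f_{\gamma,j}$ is therefore $(c^p-c)^{j/p}y_E$. This also holds for $j=0$.

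The substitution is homogeneous in $c$ and the $y_l$ together, so the leading term of $\bar f_{\gamma,j}$ is $\pm c^{j/p}y_E$. The set $E$ determines $\gamma$, and then the degree determines $j$. Thus the $\bar f_{\gamma,j}$ of any one degree have distinct leading monomials.
\end{proof}

\begin{proposition}\label{inv}
The kernel $I$ of $\Delta$ on $M\otimes\Q/\Zp$ is the direct sum of
\begin{itemize}
\item the groups $f_{\gamma,0}\otimes\Q/\Zp$, for $\gamma\in\W_r$, and
\item the cyclic groups of order $q_p(\gamma,j)$ generated by $f_{\gamma,j}/q_p(\gamma,j)$, for $(\gamma,j)\in S_p$ with $j>0$.
\end{itemize}
The intersection of $I$ with $\F^m\otimes\Q/\Zp$ is the sum of those summands for which $o(\gamma,j)\ge m$.
\end{proposition}

\begin{proof}
By Lemma \ref{indep} the $f_{\gamma,j}$ are part of a basis of $M$. So the stated groups have the stated orders and form a direct sum $I'$, and $I'\subset I$ by \eqref{props}. Write $I[q]$ for the subgroup killed by $q$, which is the kernel of $\Delta$ on $M/qM$. Reduction modulo $p$ gives an exact sequence
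\[
0\to I[q/p]\to I[q]\to Z_q\to0 .
\]
By Lemma \ref{upper},
\[
|I[q]|\le\prod_{1<q'\mid q}p^{|S_{q'}|}=|I'[q]| .
\]
This holds for every $q$, so $I=I'$.

The $f_{\gamma,j}$ with $o(\gamma,j)\ge m$ lie in $\F^m\otimes\Zp$. By Lemma \ref{indep}, the others map to part of a basis of $(M_r/\F^m)\otimes\Zp$. This proves the last statement.
\end{proof}

\section{Floer homology for $\Sigma_g\times S^1$}\label{floer}

\subsection{The case of integer coefficients}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with $Q(r)$. On $M_1$ define
\[
\langle1,t\rangle=-\langle t,1\rangle=1,\qquad \langle1,1\rangle=\langle t,t\rangle=0 .
\]
The tensor power of this form is a perfect $\tau$-invariant pairing on $M_r$, for which $(\F^m)^\perp=\F^{r+1-m}$. It identifies $\Hom(Q(r)_m,\Q/\Z)$ with the kernel of $\Delta$ on $\F^{r+1-m}\otimes\Q/\Z$.

Pair with each $f_{\gamma,0}$. For every prime $p$, pair also with each $f_{\gamma,j}$ having $j>0$, and reduce modulo $q_p(\gamma,j)$. Keeping the pairs with $o(\gamma,j)\ge r+1-m$, we obtain homomorphisms
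\[
Q(r)_m\longrightarrow\bigoplus_\gamma\Z\ \oplus\ \bigoplus_{p,\gamma,j}\Z/q_p(\gamma,j),
\]
under which $U$ corresponds to the projection that forgets summands. By Proposition \ref{inv}, these maps become isomorphisms on applying $\Hom(-,\Q/\Z)$. Hence they are isomorphisms.

So $Q(r)$ is a direct sum of towers. The tower indexed by $(\gamma,j)$ begins at $m=r+1-o(\gamma,j)$, which is degree
\[
r-2o(\gamma,j)-\tfrac12=n(\gamma)-2j/p-\tfrac12 .
\]
These are the torsion towers of the theorem, together with one $\T_{n(\gamma)-1/2}$ for each walk.

Next consider $K(r)$, which is free abelian because it is contained in $\bigoplus_mM_r/\F^m$. By the above, $\coker\Delta$ has rank $|\W_r|$, and hence so does $\ker\Delta$. The $f_{\gamma,0}$ are independent modulo every prime, so they form a basis of $\ker\Delta$. They are homogeneous, so $M_r/(\ker\Delta+\F^m)$ and its subgroup $R(r)_m$ are free abelian. The kernel of $K(r)\to R(r)$ has one tower for each walk. This tower begins at $m=k(\gamma)+1$, so it is $\T_{1/2-n(\gamma)}$.

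Both extensions split, by the following observation. For an abelian group $G$ and a graded $\Z[U]$-module $X$, a graded module map $X\to G\otimes\T_d$ is the same thing as a group homomorphism $X_d\to G$. Suppose that $X'\subset X$ is a finite sum of modules $G\otimes\T_d$, and that $X/X'$ is free abelian. Then the projections of $X'$ to its summands extend to $X$, so $X'$ is a direct summand. We apply this to the sequence of Proposition \ref{model} and to $K(r)\to R(r)$.

Finally, there are $\binom rk-\binom r{k-1}$ walks in $\W_r$ with $k$ down steps. Counting the basis elements $x_Iz_S$ of $\Lambda^{g-n}$ and of $\Lambda^{g-n-2}$ therefore gives
\begin{equation}\label{pin}
\sum_r\nu_r\,\#\{\gamma\in\W_r:n(\gamma)=n\}=\pi_n .\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Corollary \ref{lowest}]
We must minimize $n(\gamma)-2j/p$ over walks of length at most $g$ with $q\mid j$ and $w_j(\gamma)\ge q$. Such a walk reaches height $j+q$ and ends above $j$, so
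\[
n(\gamma)\ge\max\{j,\,2j+2q-2-g\}.
\]
The resulting lower bound is smallest when $j=q$. It is attained by a walk that rises straight to $2q$ and then descends to height $1+\max\{q,4q-2-g\}$.
\end{proof}

\subsection{The reduced part}
Put $b_l=B_l/l!$.

\begin{proposition}\label{bern}
Let $\Bbbk$ be a commutative ring in which $g!$ is invertible. Then
\[
HF^+_{red}(\Sigma_g\times S^1,\so;\Bbbk)\cong\bigoplus_{n=3}^gR_n^{\pi_n}.
\]
Here $R_n$ has in degree $2m-n-\frac32$ the submodule of $\Bbbk^{m-1}$ spanned by the columns of
\[
(b_{j-i})_{1\le i<m,\ m<j\le n},
\]
and $U$ deletes the last coordinate.
\end{proposition}

\begin{proof}
For $h\le g$, the sequence \eqref{CG} splits over $\Bbbk$ by the map
\[
f\mapsto f+\frac{t'-t}{h}\,\frac{\partial f}{\partial t},
\]
which preserves degree and commutes with $\tau$. So $M_r\otimes\Bbbk$ is the sum over all walks of $V_{n(\gamma)+1}\otimes\Bbbk$, with degrees raised by $k(\gamma)$. By Proposition \ref{model} and \eqref{pin}, it is enough to evaluate \eqref{Rdef} on $V_{n+1}\otimes\Bbbk$, placing level $m$ in degree $2m-n-\frac32$.

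The normalized Bernoulli polynomials $\beta_j=\sum_ib_{j-i}t^i/i!$, for $0\le j\le n$, form a basis. They satisfy $\beta_0=1$ and $\Delta\beta_j=t^{j-1}/(j-1)!$. Thus $\ker\Delta$ consists of the constants, and $\G^m$ is spanned by the constants and the $\beta_j$ with $j>m$. Now use the basis $t^i/i!$, $1\le i<m$, of the quotient by $\ker\Delta+\F^m$. The result is zero unless $2\le m\le n-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{red}]
Over a field, a finite-dimensional graded module is determined by the ranks of the powers of $U$ between its graded pieces. For $m'\le m$, the rank of $U^{m-m'}$ from level $m$ to level $m'$ of $R_n$ is the rank of
\begin{equation}\label{hankel}
(b_{j-i})_{1\le i<m',\ m<j\le n}.
\end{equation}
Here $j-i\ge2$, so an entry vanishes unless $i\equiv j\pmod2$. The matrix therefore splits into two blocks, one for each parity.

By Euler's formula, $b_{2l}=(-1)^{l-1}2\sum_{s\ge1}x_s^l$ with $x_s=(2\pi s)^{-2}$. After we reverse the order of the rows and change signs of rows and columns, each block has entries $2\sum_sx_s^{l_0+a+b}$, where $a,b\ge0$ and $l_0\ge1$. Its leading square submatrices are Gram matrices of $1,x,x^2,\dots$ for a positive measure with infinite support. So each block has maximal rank over $\Q$.

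Let $i_1<\dots<i_e$ be the integers of one parity in $[1,n]$. The corresponding block then has rank
\[
\#\{a:\ i_a<m'\text{ and }m<i_{e+1-a}\}.
\]
Hence $R_n$ has one cyclic summand for each pair $(i,j)=(i_a,i_{e+1-a})$ with $j-i\ge2$, supported in the levels $i<m<j$. This summand is $\mathcal C(j-i-1,\,2i-n+\frac12)$. For odd $n$ we have $j=n+1-i$. For even $n$ we have $j=n-i$ if $i$ is odd, and $j=n+2-i$ if $i$ is even. This gives (a).

For (b), recall that $R_n$ is supported in the levels $2\le m\le n-1$. So $U^{g-3}$ can be nonzero only on $R_g$, from $m=g-1$ to $m'=2$. There the matrix \eqref{hankel} is the single entry $b_{g-1}$. The last sentence of (b) is Kummer's criterion.
\end{proof}

\section{$HF^\infty$ for other manifolds}\label{other}

By \eqref{flip}, $HF^\infty(\Sigma_g\times S^1)$ is computed by an operator of the form $\exp(\alpha)-1$, whereas cup homology is computed by $\alpha$. For a single 2-form $\alpha$ the results are isomorphic \cite{FM}. We show that this fails for several forms at once. In this section $\Bbbk$ is $\Zp$ or $\Fp$.

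\subsection{An example in linear algebra}
Let $A=\{1,\dots,2p-1\}$ and $X=\{u,v\}\sqcup A$. Let $H$ be the free abelian group of rank $6p-1$ with basis $e_i$ $(i\in X)$ and $\xi_a,\eta_a$ $(a\in A)$. Put $\Lambda=\Lambda^*H\otimes\Bbbk$. Set $z_a=e_a\xi_a$ and $z'_a=e_a\eta_a$, and define
\[
\alpha_u=\sum_{a}z_a,\qquad\alpha_v=\sum_az'_a,\qquad\alpha_a=e_u\xi_a+e_v\eta_a\quad(a\in A).
\]
The divided powers $\alpha_i^{[l]}=\alpha_i^l/l!$ are integral forms, and hence so is $\exp(\alpha_i)$. Let $\mathfrak a\subset\Lambda$ be the ideal generated by the $\alpha_i$.

\begin{lemma}\label{ideal}
The ideal generated by the elements $\exp(\alpha_i)-1$ contains an element $\rho$ whose lowest-degree term $\rho_0$ is not in $\mathfrak a$.
\end{lemma}

\begin{proof}
The element $\varepsilon_i=\sum_{l=1}^{p-1}\alpha_i^{l-1}/l!$ is a unit of $\Lambda$, and
\[
\varepsilon_i^{-1}(\exp(\alpha_i)-1)=\alpha_i+\alpha_i^{[p]}+(\text{terms of degree}>2p).
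\]
Since the generators anticommute, $\sum_{i\in X}e_i\alpha_i=0$. Therefore
\[
\rho=\sum_{i\in X}e_i\varepsilon_i^{-1}(\exp(\alpha_i)-1)
\]
is the sum of $\rho_0=\sum_ie_i\alpha_i^{[p]}$ and terms of higher degree.

Write $z_S=\prod_{a\in S}z_a$. Define a linear map $\varphi:\Lambda\to\Fp$ by
\[
\varphi(e_uz_S)=1\quad(|S|=p),\qquad\varphi(e_vz'_az_S)=-1\quad(|S|=p-1,\ a\notin S),
\]
and by $\varphi=0$ on the remaining monomials. Up to sign, the only products of an $\alpha_i$ with a monomial in which one of the displayed monomials occurs are the following:
\begin{align*}
&\alpha_u\cdot e_uz_S&&(|S|=p-1),\\
&\alpha_v\cdot e_vz_S&&(|S|=p-1),\\
&\alpha_u\cdot e_vz'_az_S&&(|S|=p-2,\ a\notin S),\\
&\alpha_a\cdot e_az_S&&(|S|=p-1,\ a\notin S).
\end{align*}
Because $|A|=2p-1$, each of the first three is a sum of exactly $p$ monomials on which $\varphi$ takes the same value. The fourth equals $-e_uz_{S\cup\{a\}}-e_vz'_az_S$. Hence $\varphi(\mathfrak a)=0$.

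In $\rho_0$, each monomial of $e_v\alpha_v^{[p]}$ contains at least two of the $\eta_a$. Any monomial of $e_a\alpha_a^{[p]}$ contains both $e_u$ and $e_v$. So
\[
\varphi(\rho_0)=\varphi(e_u\alpha_u^{[p]})=\binom{2p-1}p=1\in\Fp .\qedhere
\]
\end{proof}

\subsection{The spectral sequence}
All manifolds below have torsion-free $H_1$ and carry their torsion spin$^c$ structure. We set $U=1$, so that $HF^\infty$ stands for the sum of two consecutive degrees. Cobordism maps and their composition law are taken from \cite{OS3}; their signs will not matter. We need three facts.

\smallskip
(F1) The fully twisted group $\underline{HF}^\infty(Y)$ is $\Z[U,U^{-1}]$, with $H^1(Y)$ acting trivially \cite[Theorem 10.12]{OS2}. The universal coefficient spectral sequence therefore has
\[
E^2(Y)=H_*(H^1(Y);\Bbbk)=\Lambda^*H^1(Y)\otimes\Bbbk .
\]
It is a module over $\Lambda^*H_1(Y)$ by cap product. We identify $E^2(Y)$ with $\Lambda^*H_1(Y)\otimes\Bbbk$ by contracting into a generator of the top exterior power. Then $d_s$ raises degree by $s$, and $d_2=0$ by parity. Up to signs, $d_3$ is multiplication by a 3-form $\kappa_Y$. The conjecture of \cite{OSplumb} says that $\kappa_Y=\pm\mu_Y$ and $E^4=E^\infty$.

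For a connected sum $Z$ of copies of $S^1\times S^2$, the twisted complex is a Koszul resolution and all differentials vanish. In that case $HF^\infty(Z)$ is the free module $\Lambda^*H_1(Z)\otimes\Bbbk$, filtered by degree.

\smallskip
(F2) Let $Y_0$ be 0-surgery on a nullhomologous knot in $Y$ with meridian $\theta$. The 2-handle map $HF^\infty(Y)\to HF^\infty(Y_0)$ is the limit of a map of spectral sequences, which on $E^2$ is multiplication by $\pm\theta$.

This is because the twisted 2-handle map is $H^1(Y)$-equivariant and is an isomorphism on $\underline{HF}^\infty$; compare \cite[Proposition 2.4]{LR}. Indeed, consider the twisted surgery sequence \cite[\S\S9--10]{OS2}
\[
\underline{HF}^+(Y)[T^{\pm1}]\to\underline{HF}^+(Y_0)\to\underline{HF}^+(Y_1)[T^{\pm1}].
\]
In large degrees $T-1$ kills the middle term, and it is injective on the last term. So the first map is onto in large degrees, which gives the isomorphism. The map on $E^2$ is then, up to sign, the one induced by the inclusion $H^1(Y)\subset H^1(Y_0)$.

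\smallskip
(F3) Let $Z=\#^{2g}S^1\times S^2$, and let $\alpha\in\Lambda^2H_1(Z)$ be the symplectic form, so that $\mu_{\Sigma_g\times S^1}=\pm\theta\alpha$. The 2-handle map $HF^\infty(Z)\to HF^\infty(\Sigma_g\times S^1)$ kills the ideal generated by $\exp(\alpha)-1$.

Indeed, in the exact sequence for large positive surgery, this map is preceded by the sum of the vertical and horizontal maps of \cite{OSsurg}. In large degrees that sum has the same image as $1+J$. A class $\zeta\in H_1(Z)$ acts on $C$ by $\iota_\zeta+U\,PD(\zeta)\wedge$ (see \cite[\S3]{JM}), and conjugation by $\psi$ turns this action into $\iota_\zeta$. So \eqref{flip} says that $-J$ is the action of $\exp(\pm\alpha)$, and the two signs give the same ideal.

The statement persists when further summands $S^1\times S^2$ are added away from the knot. This is because the 1-handle maps commute with the 2-handle map and with the action of $H_1$, and preserve the top generator.

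\subsection{Proof of Theorem \ref{counter}}
Let $L_0$ be an unlink whose meridians are the given basis of $H$, and let $Z$ be 0-surgery on $L_0$. Each $\alpha_i$ is a sum of $g_i$ products of disjoint pairs of basis elements. So we can choose a knot $K_i$ such that $L_0\cup K_i$ is the standard surgery diagram of $\Sigma_{g_i}\times S^1$, with symplectic form $\alpha_i$, together with split unknots.

Place the $K_i$ disjointly. Use crossing changes between different $K_i$ to make all linking numbers zero. Then use Borromean moves to make zero all triple linking numbers that involve two or three of the $K_i$. None of these moves changes any of the links $L_0\cup K_i$.

Let $Y$ be 0-surgery on the whole link, and let $Y_i$ be 0-surgery on $L_0\cup K_i$. If $\theta_i$ is the meridian of $K_i$, then $H_1(Y)=H\oplus\langle\theta_i:i\in X\rangle$ has rank $8p$. The cup product form is given by the triple linking numbers, so after orienting the $K_i$ suitably,
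\[
\mu=\mu_Y=\sum_{i\in X}\theta_i\alpha_i .
\]
Put $\tilde\Lambda=\Lambda^*H_1(Y)\otimes\Bbbk$ and $\Theta=\prod_i\theta_i$. Since $\mu$ is homogeneous of degree one in the $\theta_i$,
\begin{equation}\label{top}
\mu\tilde\Lambda\cap\Theta\Lambda=\Theta\mathfrak a .
\end{equation}

The map $\Lambda=HF^\infty(Z)\to HF^\infty(Y)$ induced by all the 2-handles factors through each $HF^\infty(Y_i)$. By (F3) it kills the element $\rho$ of Lemma \ref{ideal}. By (F2) the induced map on $E^2$ is multiplication by $\pm\Theta$. Hence
\begin{equation}\label{dies}
\Theta\rho_0\text{ is a permanent cycle whose class in }E^\infty(Y)\text{ is zero.}
\end{equation}
On the other hand, $\Theta\rho_0\notin\mu\tilde\Lambda$ by \eqref{top} and Lemma \ref{ideal}. So it is impossible that $\kappa_Y=\pm\mu$ and $E^4=E^\infty$ over $\Bbbk$. Taking $\Bbbk=\Zp$, and using the exactness of localization, we see that the conjecture fails over $\Z$.

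It remains to prove the rank inequality, without assuming any formula for $d_3$. Take $\Bbbk=\Fp$. Since $\kappa_Z=0$, (F2) gives $\kappa_{Y_i}=\theta_i\kappa_i$ for some 2-form $\kappa_i\in\Lambda$. By (F2) and (F3), the class $\theta_i\alpha_i$ becomes zero in $E^\infty(Y_i)$. It has degree 3, so it must be a multiple of $d_3(1)$. Hence $\kappa_i$ is a nonzero scalar multiple of $\alpha_i$.

By (F2) again, setting $\theta_l=0$ for all $l\ne i$ in $\kappa_Y$ gives $\pm\kappa_{Y_i}$. So we may rescale the $\theta_i$, which changes neither the rank of multiplication by $\mu$ nor \eqref{top}, and assume that
\[
\kappa_Y=\mu+(\text{terms of degree at least two in the }\theta_i).
\]
Filter $\tilde\Lambda$ by degree in the $\theta_i$. The associated graded space of $\kappa_Y\tilde\Lambda$ contains $\mu\tilde\Lambda$, and there are two cases.

If the containment is strict, then $\dim\kappa_Y\tilde\Lambda>\dim\mu\tilde\Lambda$, and so $\dim E^4(Y)<\dim HC^\infty(Y;\Fp)$.

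If it is an equality, then $\dim E^4(Y)=\dim HC^\infty(Y;\Fp)$. Comparing the last step of the filtration with \eqref{top} gives $\kappa_Y\tilde\Lambda\cap\Theta\Lambda=\Theta\mathfrak a$. So $\Theta\rho_0$ is nonzero in $E^4(Y)$, and \eqref{dies} gives $\dim E^\infty(Y)<\dim E^4(Y)$.

In both cases $\dim HF^\infty(Y;\Fp)<\dim HC^\infty(Y;\Fp)$. By the universal coefficient theorem, the integral groups are not isomorphic either. \qed

\end{document}
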